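\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\nn}{\mathbf n}

\begin{document}

\title[Ends of $4d$ noncollapsed steady Ricci solitons]{Classification of the ends of $4d$ noncollapsed steady Ricci solitons with curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^4,g,f)$ be a $\kappa$-noncollapsed steady gradient Ricci soliton which is not Ricci flat, whose scalar curvature tends to zero and whose potential is bounded below. No sign is imposed on the curvature. We prove that the curvature operator is positive away from a compact set, and that $(M,g)$ converges exponentially at infinity to a finite quotient of the Bryant soliton or of one of Lai's solitons.
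\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $(M^4,g,f)$ be a complete connected steady gradient Ricci soliton which is not Ricci flat, normalized by
\begin{equation}\label{soliton}
\Ric=\nabla^2f,\qquad R+|\nabla f|^2=1.
\end{equation}
We assume that it is $\kappa$-noncollapsed on all scales, as singularity models are. Let $\phi_t$ be the flow of $-\nabla f$, so that $g(t)=\phi_t^*g$ is a Ricci flow. The geometry of $M$ at infinity is usually studied through the limits of the rescaled flows
\begin{equation}\label{rescale}
\big(M,\ R(p_i)\,g(R(p_i)^{-1}t);\ p_i\big),\qquad p_i\to\infty .
\end{equation}

Chow--Deng--Ma \cite{CDM} analyzed these limits when $\Ric\ge0$ away from a compact set. Zhao--Zhu \cite{ZZ1,ZZ2} assumed $\Rm\ge 0$ and $\Ric>0$ away from a compact set. They showed, in all dimensions $n\ge4$, that a limit with compact cross-section is of type I and forces linear curvature decay. When the sectional curvature is nonnegative everywhere, the classification in dimension four was recently completed by Deng \cite{Deng}, using the symmetry theorem of Fang \cite{F1} (see also \cite{F2,HHS,MMS}). The nonflat examples are the Bryant soliton, Lai's $O(3)\times\mathbb Z_2$-invariant solitons \cite{Lai}, and the product of a line with the $3d$ Bryant soliton.

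A four-dimensional singularity model need not have nonnegative curvature, so one would like to remove the sign conditions. It is observed in \cite{CDM} that the known examples which do not split, including those of Appleton \cite{App}, are positively curved near infinity. We show that this is always so under the decay condition
\begin{equation}\label{decay}
\lim_{x\to\infty}R(x)=0,\qquad \inf_M f>-\infty .
\end{equation}
Conditions of this kind are used in \cite{Chan,CZ}. The solitons of Bryant, Appleton and Lai satisfy (\ref{decay}). If $\Ric(\nabla f,\nabla f)\ge0$ near infinity, the second half of (\ref{decay}) follows from the first \cite[Theorem 2.1]{CDM}.

\begin{theo}\label{main-positive}
Let $(M^4,g,f)$ be a complete $\kappa$-noncollapsed steady gradient Ricci soliton which is not Ricci flat and satisfies (\ref{soliton}) and (\ref{decay}). Then its curvature operator is positive away from a compact set. More precisely, for every $\delta>0$ we have $\Rm\ge e^{-\delta f}I$ away from a compact set.
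\end{theo}

Thus, in dimension four, (\ref{decay}) implies the sign conditions of \cite{CDM,ZZ1,ZZ2}. Our main theorem identifies the end itself.

\begin{theo}\label{main-end}
Let $(M^4,g,f)$ be as in Theorem \ref{main-positive}. There are a complete noncollapsed steady gradient Ricci soliton $(N^4,\bar g,F)$ with positive curvature operator, a finite group $\Gamma$ of isometries of $N$ acting freely away from the minimum point of $F$, and a diffeomorphism $\Psi$ between neighborhoods of infinity in $M$ and in $N/\Gamma$, such that
\begin{equation}\label{exp}
|\nabla^j(\Psi^*\bar g-g)|+|\nabla^j(F\circ\Psi-f)|\le C_je^{-cf},\qquad j\ge0,
\end{equation}
for some $c>0$. Moreover, one of the following holds:
\begin{enumerate}
\item[(A)] $N$ is the Bryant soliton;
\item[(B)] $N$ is one of Lai's solitons, and $\Gamma$ is trivial or $\mathbb Z_2$.
\end{enumerate}
\end{theo}

Lai's family is understood as in \cite[Theorem 1.4]{Deng}. That theorem is used only to name $N$ after $N$ has been constructed. By (\ref{exp}), the known asymptotics of the models pass to $M$. For example, writing $\Sigma_r=\{f=r\}$, we obtain the exact rate of curvature decay.

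\begin{cor}\label{cor-decay}
Let $(M^4,g,f)$ be as in Theorem \ref{main-positive}. Then either
\[
\lim_{x\to\infty}R(x)f(x)=\frac32\qquad\text{or}\qquad \lim_{r\to\infty}\frac{r}{\log r}\max_{\Sigma_r}R=1 .
\]
If $M$ is simply connected at infinity and is not the Bryant soliton, then the second alternative holds and $M$ is exponentially asymptotic to one of Lai's solitons.
\end{cor}

The closest earlier results without a sign condition are the following. Bamler--Chow--Deng--Ma--Zhang \cite{BCDMZ} studied the tangent flows at infinity of $4d$ steady singularity models, and described the end to leading order when the tangent flow is $(S^3/\Gamma)\times\R$. Bamler--Lai \cite{BL} proved exponential Bryant asymptotics for asymptotically cylindrical flows with dominant linear mode. From this, Chan--Lai \cite{CL} deduced that a steady soliton asymptotic to $S^{n-1}\times\R$ is the Bryant soliton. This covers case (A) when $\Gamma$ is trivial. The main new content here is case (B), where the limits of (\ref{rescale}) have noncompact cross-sections.

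Theorem \ref{main-end} concerns the end only. We do not decide whether $M=N$ in case (B) with trivial $\Gamma$, nor which quotient ends bound smooth solitons. Solitons which violate (\ref{decay}) are not treated.

The proof has three parts. First, the level sets of $f$ almost evolve by the $3d$ Ricci flow. A Hamilton--Ivey type argument and a barrier then give $\Rm\ge-Ce^{-f/2}I$. Since $\Sigma_r$ has diameter $o(r)$, the Harnack inequality along $\Sigma_r$ costs only a factor $e^{o(r)}$. This leaves room to run the strong maximum principle in spite of the error term, which proves Theorem \ref{main-positive}. Second, we find level sets whose intrinsic curvature dominates the square of their second fundamental form; otherwise the heat flow would produce an almost parallel vector field. Third, we cut $M$ along such a level set, fill in the universal cover of the end with positive curvature operator, and run the Ricci flow. The flow hardly changes the end, and it subconverges to $N$. Thus we never have to match asymptotic expansions or to prove a symmetry of the end.

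Section 1 contains three elementary lemmas. The limits of (\ref{rescale}) are determined in Section 2. The three parts just described occupy Sections 3, 4 and 5, and the results above are deduced in Section 6.

\section{Preliminaries}

Throughout, $(M,g,f)$ is as in Theorem \ref{main-positive}, and $f(o)=\min f=1$. Constants $C,c>0$ may depend on the soliton. ``Far out'' means ``where $f$ is sufficiently large''. Differential inequalities for eigenvalues and distance functions are meant in the barrier sense. We assume that $M$ is orientable; this is justified in Section 6.

Let $L=\Delta+\nabla_{\nabla f}$. On curvature quantities, $-L$ is the heat operator of $g(t)$. We have $R>0$ by \cite{Chen}, and
\begin{gather}
Lf=1,\quad LR=-2|\Ric|^2,\quad L\Rm=-2Q(\Rm),\quad Le^{-f/2}\le-\tfrac14e^{-f/2},\label{identities}\\
\nabla R=-2\Ric(\nabla f),\qquad |\Rm(\cdot,\cdot,\cdot,\nabla f)|\le C|\nabla\Ric|.\label{codazzi}
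\end{gather}
Here $Q(S)=S^2+S^\#$ is normalized as in \cite{BW}, and $Q(S)\ge0$ if $S\ge0$. The eigenvalues of $\Ric$ are denoted by $\lambda_1\le\dots\le\lambda_4$.

Chan \cite{Chan} proved that, in dimension four, $R\to0$ implies
\begin{equation}\label{chan}
|\Rm|\le CR .
\end{equation}
In particular $M$ has bounded geometry. By (\ref{decay}), $|\nabla f|\to1$, and for each small $\eta>0$ every trajectory of $-\nabla f$ reaches the compact set $\{R\ge\eta\}$. Hence $f(x)/d(o,x)\to1$. So for large $r$ the level sets $\Sigma_r$ are compact and mutually diffeomorphic. They are connected, since $M$ has one end \cite{MW}. We put $\nn=\nabla f/|\nabla f|$.

\begin{lem}\label{diam}
The diameter of $\Sigma_r$ in $M$ is $o(r)$.
\end{lem}

\begin{proof}
Fix a large $r_0$ and let $x,y\in\Sigma_{r_0}$. On balls of any fixed radius about $\phi_{-t}(x)$ and $\phi_{-t}(y)$, the curvature tends to zero as $t\to\infty$, uniformly in $x,y$. By \cite[Lemma 8.3(b)]{P}, $d(\phi_{-t}(x),\phi_{-t}(y))=o(t)$ uniformly. Every point of $\Sigma_r$ has the form $\phi_{-t}(x)$ with $t=r+o(r)$.
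\end{proof}

Let $K$ be the restriction of $\Rm$ to $\Lambda^2(\nn^\perp)\cong\nn^\perp$, with eigenvalues $k_1\le k_2\le k_3$. We measure its pinching through the Einstein tensor. Set
\[
G=\tfrac12Rg-\Ric,\qquad a=\lambda_{\min}(G)/R,\qquad L_R=L+2\nabla_{\nabla\log R}.
\]
For a unit vector $v$, $G(v,v)$ is the trace of $\Rm$ on $\Lambda^2(v^\perp)$. Also $L_R(u/R)=(RLu-uLR)/R^2$. In particular $L_R(e^{-f/2}/R)<0$ far out.

\begin{lem}\label{ode}
Put $E=|\nabla\Ric|$. Far out, $aR=k_1+O(E)$, and a lowest unit eigenvector $v$ of $G$ satisfies
\begin{equation}\label{LG}
-(LG)(v,v)=2(k_1^2+k_2k_3)+O(RE).
\end{equation}
Moreover, there is $c_0>0$ such that
\begin{equation}\label{La}
L_Ra\le-c_0Ra^2\left(\tfrac16-a\right)+CE .
\end{equation}
\end{lem}

\begin{proof}
By (\ref{chan}) we may assume that $E/R$ is small. By (\ref{codazzi}), $\Rm=K\oplus0+O(E)$, and so $G=K\oplus\frac R2+O(E)$. Since $k_1\le R/6+O(E)$, we get $aR=k_1+O(E)$. Also, the normal part of $v$ is $O(E/R)$, and its tangential part $v'$ satisfies $Kv'=k_1v'+O(E)$. Up to $O(RE)$, the tangential block of $-LG$ is $2(K^2+K^\#)$. Since $K^\#=K^2-(\tr K)K+\sigma_2(K)$, this gives (\ref{LG}).

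Next, $-LR=4\sum_{i\le j}k_ik_j+O(RE)$. It follows that
\[
L_Ra\le-4R^{-2}\big(k_2^2(k_3-k_1)+k_3^2(k_2-k_1)\big)+CE .
\]
The bracket is at least $\frac1{12}k_1^2(k_3-k_1)$. This is clear if $|k_2|\ge|k_1|/2$. Otherwise $k_1<0$ and $k_2-k_1\ge|k_1|/2$, while $\tr K>0$ gives $k_3\ge|k_1|/2$ and $3k_3\ge k_3-k_1$. Finally $k_3-k_1\ge R(\frac16-a)-CE$, and (\ref{La}) follows.
\end{proof}

The next lemma is a pointwise, quantitative form of Hamilton's strong maximum principle.

\begin{lem}\label{smp}
Let $S\ge0$ be a symmetric endomorphism field of a tensor bundle, with $LS\le0$. Suppose that $\varrho^j|\nabla^jS|\le A$ on $B(x,\varrho)$ for $j\le3$, and that $\varrho^{2j}|(\nabla_{\nabla f})^jS|\le A$ on $\{\phi_t(x):|t|\le\varrho^2\}$ for $j\le2$. Then every unit vector $v$ at $x$ satisfies
\[
\varrho\,|(\nabla S)v|+\varrho^2|\langle(LS)v,v\rangle|\le C(A)\langle Sv,v\rangle^{1/8}.
\]
\end{lem}

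\begin{proof}
Let $u=\langle Sv,v\rangle$. We may assume $0<u\le1$; if $u=0$, add a small multiple of the identity to $S$. Transport $v$ in parallel along a geodesic of speed $\varrho$ through $x$, and let $w(s)=\langle Sv,v\rangle$ for $|s|\le1$. As $w\ge0$ is bounded in $C^3$, we have $|w'(0)|\le Cu^{1/2}$ and $w''(0)\ge-Cu^{1/3}$. The same argument along the trajectory gives $\varrho^2|\langle(\nabla_{\nabla f}S)v,v\rangle|\le Cu^{1/2}$. Since $LS\le0$, the sum of $w''(0)$ over four orthonormal directions is at most $Cu^{1/2}$. Hence $|w''(0)|\le Cu^{1/3}$ in every direction, which bounds the second term.

For $s=u^{1/4}$ we now have $w(s)\le Cs^3$. Thus $|Sv|\le Cs^{3/2}$ at the parameters $0$ and $s$. Taylor's formula gives $\varrho|(\nabla S)v|\le Cs^{1/2}$.
\end{proof}

\section{Split limit flows}

We first show that the limits of (\ref{rescale}) exist and split. Under $\Ric\ge0$ near infinity this is proved in \cite{CDM}.

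\begin{prop}\label{split}
For any $p_i\to\infty$, a subsequence of (\ref{rescale}) converges smoothly, for $t\le0$, to the product of a line and a $3d$ $\kappa'$-solution. The field $\nn$ converges to the direction of the line.
\end{prop}

\begin{proof}
Fix a small $\epsilon>0$. Call a point good if the flow rescaled at that point, together with $\nn$, is $\epsilon$-close to such a product. At good points $|\nabla R|\le CR^{3/2}$ and $|\partial_tR|\le CR^2$. By Perelman's compactness theorem, it suffices to show that all points far out are good.

\emph{Step 1. There is $A_0$ such that points with $f\ge A_0$ and $Rf^2\ge A_0$ are good.}
Otherwise there are bad points $p_i\to\infty$ with $Rf^2(p_i)\to\infty$. Let $r_i=f(p_i)/2$ and $m=\min(f-r_i,r_i)$. Among the bad points of $\{f>r_i\}$, choose $x_i$ at which $Rm^2$ is at least half of its supremum. Put $q_i=R(x_i)$ and $d_i=m(x_i)$. Then $q_i\to0$ and $q_id_i^2\to\infty$, and every point of $\{f\ge f(x_i)-d_i/2\}$ with $R>8q_i$ is good.

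Superlevel sets of $f$ are invariant under $\phi_t$ for $t\le0$. Let $b_i=f(x_i)-d_i/4$. Then $R+q_i$ changes by a bounded factor on backward parabolic neighborhoods of size $c(R+q_i)^{-1/2}$ centered in $\{f\ge b_i\}$. By (\ref{chan}) and Shi's estimates,
\begin{equation}\label{shi-q}
|\nabla^j\Rm|\le C_j(R+q_i)^{1+j/2}\quad\text{on }\{f\ge b_i\}.
\end{equation}

Consider the compact set $\Omega_i=\{f\ge b_i,\ R\ge q_i^{5/4}\}$. On it $E\le CR^{6/5}=o(R)$. The function $\Lambda=4+\log(R/q_i^{5/4})$ satisfies $L_R\Lambda=|\nabla\Lambda|^2-2|\Ric|^2/R$, and hence $L_R\Lambda^{-1}\le CR\Lambda^{-2}$. Given $\eta>0$, let
\[
\beta=\eta+A\Lambda^{-1}+Ae^{-(f-b_i)/2}/R .
\]
If $A$ is large, independently of $\eta$ and $i$, then $a+\beta>0$ on $\partial\Omega_i$ and $L_R\beta\le\frac{c_0}{12}R\beta^2$. At a negative minimum of $a+\beta$, (\ref{La}) would give
\[
0\le L_R(a+\beta)\le-\tfrac{c_0}{12}R\eta^2+o(R).
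\]
So $a\ge-\beta$ on $\Omega_i$ for large $i$. Now $\Lambda\to\infty$ where $R\ge q_i^{9/8}$, while $|\Rm|=o(q_i)$ elsewhere. Also $e^{-d_i/16}=o(q_i)$. Therefore
\begin{equation}\label{pinch-q}
\Rm\ge-o(1)(R+q_i)I\quad\text{on }\{f\ge f(x_i)-d_i/8\}.
\end{equation}

After rescaling by $q_i$, this last set contains arbitrarily large balls about $x_i$. Since $|\nabla\nn|\le CR=o((R+q_i)^{1/2})$, every local limit taken there at the scale $(R+q_i)^{-1/2}$ splits along $\nn$. Its other factor is a $3d$ Ricci flow whose slices are limits of level sets, and it has nonnegative curvature by (\ref{pinch-q}). We thus have noncollapsing, the derivative bounds (\ref{shi-q}), nonnegative curvature of local limits, and canonical neighborhoods where $R>8q_i$.

These are the inputs of the proof of Perelman's canonical neighborhood theorem \cite[Theorem 12.1]{P}; see Steps 2--4 in \cite[Section 52]{KL}. Applied to the level sets, those steps bound the curvature at bounded distance from $x_i$, show that the limit slice has bounded curvature, and extend it backward to a $\kappa'$-solution. So $x_i$ is good for some large $i$, a contradiction.

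\emph{Step 2. $Rf^2\to\infty$.}
Fix $A\ge A_0$. Suppose that $Rf^2=A$ at a point of $\Sigma_r$ with $r$ large. This point is good, so it is the center of a ball of radius $c(A)r$ on which $|\Rm|+|\nabla^2f|\le C(A)r^{-2}$. By noncollapsing, $\diam\Sigma_r\ge c'(A)r$, contrary to Lemma \ref{diam}. The same argument excludes that $Rf^2<A$ everywhere far out. As the end is connected, $Rf^2>A$ far out.
\end{proof}

We call the $3d$ factors in Proposition \ref{split} the \emph{models}. The proposition gives, far out,
\begin{equation}\label{derivatives}
|\nabla^j\Rm|\le C_jR^{1+j/2},\qquad |\langle\nabla f,\nabla R^{-1}\rangle|\le C,\qquad R\ge c/f .
\end{equation}
The last bound follows by integrating the second. By Brendle \cite{Br2}, a noncompact model is the cylinder $S^2\times\R$, the twisted cylinder $(S^2\times\R)/\mathbb Z_2$, or the Bryant soliton. All models except the two cylindrical ones have positive sectional curvature. Thus $\liminf_{x\to\infty}a\ge0$, and points far out at which $a$ is small are close to a cylindrical model.

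\begin{lem}\label{ahat}
For a large constant $C_1$, the function $\hat a=a+C_1R^{1/2}$ satisfies, far out, $\hat a\ge R^{1/2}$, and $L_R\hat a\le0$ wherever $a\le\frac17$. In particular $\Rm\ge-CR^{3/2}I$.
\end{lem}

\begin{proof}
We have $L_RR^{1/2}=R^{1/2}(\frac34|\nabla\log R|^2-|\Ric|^2/R)$. Hence there is $c_1>0$ such that $L_RR^{1/2}\le-\frac14R^{3/2}$ at points far out with $a\le c_1$. There this term absorbs the error $CE\le CR^{3/2}$ in (\ref{La}), if $C_1$ is large. Where $c_1\le a\le\frac17$, the first term of (\ref{La}) dominates all terms of order $R^{3/2}$. So the differential inequality holds far out for each large $C_1$. The minimum principle for $\hat a+Ce^{-f/2}/R$ and (\ref{derivatives}) now give $a\ge-CR^{1/2}$. It remains to enlarge $C_1$.
\end{proof}

\begin{prop}\label{dichotomy}
One of the following holds.
\begin{enumerate}
\item[(A)] All models are round spherical space forms, and $Rf\to\frac32$.
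\item[(B)] All models are noncompact. Either every large level set is an $S^3$, formed by a tube of necks and two Bryant caps, or every large level set is an $\RP^3$, formed by a tube, one Bryant cap and one cap modeled on the twisted cylinder.
\end{enumerate}
In both cases there are points $x_r\in\Sigma_r$ at which $\Rm/R$ converges to its value on $S^3\times\R$.
\end{prop}

\begin{proof}
Suppose that $\min_{\Sigma_{r_i}}a\ge c$ for some $c\in(0,\frac17)$ and $r_i\to\infty$. The minimum principle on $\{r_0\le f\le r_i\}$ gives $\hat a+Ce^{-f/2}/R\ge c$, with $C$ independent of $i$. Hence all models are uniformly pinched. They are therefore compact, and round by \cite{BHS}. Then $\langle\nabla f,\nabla R^{-1}\rangle\to\frac23$, which gives (A).

Otherwise $\min_{\Sigma_r}a\to0$. A compact model would be a positively curved limit of whole level sets, so all models are noncompact. Thus $\Sigma_r$ is covered by necks and by caps of the two kinds. By the description of such manifolds in \cite[Appendix]{MT}, either $\Sigma_r$ is as in (B), or it has no Bryant cap and has infinite fundamental group. The topology does not depend on $r$. So in the latter case all models are cylindrical, $\langle\nabla f,\nabla R^{-1}\rangle\to1$ and $Rf\to1$. The mean curvature of $\Sigma_r$ is then $(1+o(1))/r$, and $\operatorname{vol}\Sigma_r=r^{1+o(1)}$. But noncollapsing gives $\operatorname{vol}\Sigma_r\ge cr^{3/2}$. This proves (B). There we take for $x_r$ the tip of a Bryant cap.
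\end{proof}

\section{Positivity of the curvature operator}

We need a barrier which decays faster than $R$ but more slowly than $R^{3/2}$. Powers of $R$ are used as barriers in dimension three in \cite{AC,BK}. Here a correction is needed on the caps.

\begin{lem}\label{barrier}
There are $\theta>0$ and a smooth function $\psi$ such that, far out,
\[
R^{5/4}\le\psi\le CR^{5/4},\qquad L\psi\le-(2\lambda_4+\theta R)\psi ,
\]
and $\psi=R^{5/4}$ where $a$ is small.
\end{lem}

\begin{proof}
On round and on cylindrical models, $(\partial_t-\Delta)R^{5/4}=\frac54\cdot2\lambda_4R^{5/4}$. In case (A) we can therefore take $\psi=R^{5/4}$.

Consider next the $3d$ Bryant soliton, normalized as in (\ref{soliton}), with potential $F_B$. Its sectional curvature is positive, so
\[
(L+2\lambda_4)e^{-F_B}=(2\lambda_4-R)e^{-F_B}<0,
\]
where $\lambda_4$ is its largest Ricci eigenvalue. Also $(L+2\lambda_4)R^{5/4}\le-\frac18R^{9/4}$ outside a compact set. Let $\psi_B=R^{5/4}+A\chi(F_B)e^{-F_B}$. We first choose $A$ large. We then choose the cutoff $\chi$ equal to $1$ on so large a set that the errors caused by $\chi$ are much smaller than $R^{9/4}\ge cF_B^{-9/4}$. Then $\psi_B$ satisfies the required inequalities.

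The scale invariant function $z=|\nabla F_B|^2/R=|\Ric^{-1}\nabla R|^2/(4R)$ has positive derivative with respect to $F_B$, also at the tip. Hence $\psi_B=R^{5/4}(1+\Theta(z))$, where $\Theta\ge0$ is smooth and vanishes for $z\ge z_0$. Choose $c>0$ with $a\ge2c$ on $\{z\le z_0\}$.

In case (B), define $z$ far out on $\{a>c/2\}\subset M$ by the last formula for $z$, inverting $\Ric$ on the sum of its three largest eigenspaces. Put $\psi=R^{5/4}(1+\Theta(z))$ where $a>c$, and $\psi=R^{5/4}$ elsewhere. Far out, $\psi$ is locally a smooth homogeneous expression in the curvature and its derivatives. The differential inequality holds on every model. By Proposition \ref{split} it holds far out, with a smaller $\theta$.
\end{proof}

\begin{lem}\label{negative-part}
$\Rm\ge-Ce^{-f/2}I$.
\end{lem}

\begin{proof}
Let $\ell=-\lambda_{\min}(\Rm)$. At a point with $\ell>0$, let $\omega$ be a corresponding unit eigenvector and $S=\Rm+\ell I\ge0$. As in \cite{BCW}, we use the identity
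\[
Q(\Rm)=Q(S)-2\ell\Ric(S)\wedge\mathrm{id}+3\ell^2I
\]
from \cite[Lemma 2.1]{BW}. It gives $L\ell\ge-4\ell\,\langle(\Ric(S)\wedge\mathrm{id})\omega,\omega\rangle$.

Along a sequence of such points tending to infinity, $\omega$ subconverges into the kernel of the curvature operator of a limit. This kernel is spanned by forms $e\wedge e'$ with $e$ tangent to a flat factor. On it, $4\Ric\wedge\mathrm{id}\le2\lambda_4$. Hence, far out and where $\ell>0$,
\[
L\ell\ge-(2\lambda_4+\tfrac\theta2R)\ell .
\]
Both $\psi$ and $e^{-f/2}$ are strict supersolutions of this inequality far out. By Lemma \ref{ahat}, $\ell\le CR^{3/2}=o(\psi)$. The maximum principle for the quotient $\ell/(\eta\psi+Ce^{-f/2})$ gives $\ell\le\eta\psi+Ce^{-f/2}$ for all $\eta>0$, with $C$ independent of $\eta$.
\end{proof}

\begin{prop}\label{positive}
For every $\delta>0$, $\Rm\ge e^{-\delta f}I$ far out.
\end{prop}

\begin{proof}
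Let $S=\Rm+Ce^{-f/2}I\ge0$ and $P=\Ric(S)$. By (\ref{identities}), $LS\le-2Q(S)\le0$ far out. Hence also $P\ge0$ and $LP\le0$. Let $\mu_1\le\dots\le\mu_6$ be the eigenvalues of $S$, with orthonormal eigenvectors $\omega_j$. Let $p_1\le\dots\le p_4$ be the eigenvalues of $P$. The functions $\mu_1$, $p_1$ and $p_1+p_2$ are nonnegative, uniformly Lipschitz and $L$-superharmonic far out.

Suppose that the proposition fails at points $z_i\in\Sigma_{r_i}$ with $r_i\to\infty$. Call a quantity \emph{negligible} if it is $O(e^{-cr_i})$ for some $c>0$. Thus $\mu_1(z_i)$ is negligible. Let $U_i=B(z_i,2\diam\Sigma_{r_i}+1)$. For each of the three functions $u$ above, and $x,y\in U_i$, the weak Harnack inequality along a chain of unit balls gives
\[
u(y)^5\le C\|u\|_{L^1(B(y,1))}\le C^{d(x,y)+1}u(x)\le e^{o(r_i)}u(x).
\]
The last step uses Lemma \ref{diam}. So if $u$ is negligible at one point of $U_i$, it is negligible on $U_i$. In particular $\mu_1$ is negligible at the point $x_{r_i}$ of Proposition \ref{dichotomy}.

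\emph{Step 1. $p_1$ is negligible on $U_i$.}
We work at $x_{r_i}$, where $R\ge c/r_i$. There $\omega_4,\omega_5,\omega_6$ almost span $\Lambda^2(\nn^\perp)$, and $\mu_4\ge cR$. Recall that
\[
\langle S^\#\omega,\omega\rangle=\tfrac12\sum_{j,k}\mu_j\mu_k\langle[\omega_j,\omega_k],\omega\rangle^2 .
\]
The bracket $[\omega_1,\omega_3]$ is close to a unit vector of $\Lambda^2(\nn^\perp)$. Therefore $\langle Q(S)\omega_1,\omega_1\rangle\ge cR\mu_3$. Lemma \ref{smp} with $\varrho=1$ shows that $\mu_3$ is negligible. A second application shows that $q=\sum_{j\le3}\langle Q(S)\omega_j,\omega_j\rangle$ is negligible.

Now consider nonnegative algebraic curvature operators of scalar curvature one in a small closed ball about that of $S^3\times\R$, together with their ordered orthonormal eigenbases. They form a compact semialgebraic set. If $q=0$ on an element of this set, its image is a three-dimensional subalgebra of $\mathfrak{so}(4)$ close to $\mathfrak{so}(3)$. The image is then $\Lambda^2(v^\perp)$ for some $v$, and so $p_1=0$. The \L ojasiewicz inequality gives $p_1\le Cq^{\alpha}$ on this set, for some $\alpha>0$. Hence $p_1$ is negligible at $x_{r_i}$, and thus on $U_i$.

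\emph{Step 2. The contradiction.}
Since $p_1+p_2\ge c/r_i$ at $x_{r_i}$, we have $p_2\ge e^{-o(r_i)}$ on $U_i$. So $p_1$ is a simple eigenvalue on $U_i$. Let $e$ be a local unit eigenvector; it is also a lowest eigenvector of $\Ric$. By Lemma \ref{smp}, $|\nabla e|\le|(\nabla P)e|/(p_2-p_1)$ is negligible. So is $|\Ric(e)|$. Hence the function $\langle e,\nabla f\rangle^2$, which is defined on all of $U_i$, has negligible oscillation. At $x_{r_i}$ it tends to $1$.

Let $y_i$ be a minimum point of $R$ on $\Sigma_{r_i}$. By (\ref{codazzi}), $\nn$ is an eigenvector of $\Ric$ at $y_i$. By Proposition \ref{split}, $\Delta R\ge-o(R^2)$ at $y_i$. Thus
\[
2\Ric(\nabla f,\nabla f)=\Delta R+2|\Ric|^2\ge cr_i^{-2}\quad\text{at }y_i .
\]
This is not negligible, so $e\perp\nabla f$ at $y_i$. This is a contradiction.
\end{proof}

\section{Curvature estimates for level sets}

Fix $r_0$ so large that the preceding estimates hold on $\{f\ge r_0\}$. On this set $\Rm>0$, $f$ is strictly convex, and $R$ decreases along $\nabla f$. The aim of this section is the following estimate.

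\begin{prop}\label{good-level}
There are arbitrarily large $r$ such that $R\le Cr^{-19/20}$ on $\{f\ge r\}$, and the intrinsic sectional curvature of $\Sigma_r$ is at least $cr^{-21/20}$.
\end{prop}

This is clear in case (A). We assume case (B) for the rest of the section.

\subsection{The heat kernel}
Let $P_T=e^{TL}$ and $\nu_T=P_T(o,\cdot)=K_T\,dV$. Up to the diffeomorphism $\phi_{-T}$, $\nu_T$ is the conjugate heat kernel measure of $g(t)$ based at $(o,0)$, at time $-T$. The Bakry--\'Emery Ricci tensor of $L$ vanishes. Hence (see \cite[Chapter 5 and Section 9.7]{BGL}) $P_T$ does not increase the Wasserstein distance $W_1$, the measure $\nu_T$ has Gaussian concentration at the scale $\sqrt T$, and for $u\ge0$,
\begin{gather}
(P_Tu(x))^2\le e^{d^2(x,y)/2T}P_T(u^2)(y),\label{wang}\\
\|P_su\|_{L^q(\nu_T)}\le\|u\|_{L^2(\nu_{T+s})}\quad\text{if }q\ge2\text{ and }T+s\ge(q-1)T.\label{hyper}
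\end{gather}
Bamler's estimates (\cite[Corollary 3.7, Proposition 5.13]{Bam1}, \cite[Appendix A]{Bam2}) give
\begin{equation}\label{bamler}
\iint d^2\,d\nu_T\,d\nu_T\le CT,\qquad\int(R+|\nabla\log K_T|^2)\,d\nu_T\le\frac2T .
\end{equation}
Finally, $Le^{\lambda f}\le(\lambda+\lambda^2)e^{\lambda f}$ implies
\begin{equation}\label{tails}
\int e^{\lambda f}d\nu_T\le e^{\lambda+(\lambda+\lambda^2)T},\qquad\lambda\in\R .
\end{equation}

\begin{lem}\label{center}
For large $T$ there is $o_T\in\Sigma_T$ with $R(o_T)\le C/T$ and $\int d^2(o_T,\cdot)\,d\nu_T\le CT$, such that
\begin{equation}\label{R-growth}
R(x)\le C\Big(\frac{\log T}T+\frac{d^2(x,o_T)}{T^2}\Big),\qquad x\in M .
\end{equation}
In particular $\|R\|_{L^q(\nu_T)}\le C_q\log T/T$ for every $q<\infty$.
\end{lem}

\begin{proof}
On $\{f>r_0\}$ let $d_0=d(\cdot,\Sigma_{r_0})$ and $\xi=d_0-(f-r_0)\ge0$. Convexity of $f$ along shortest geodesics from $\Sigma_{r_0}$ gives $\langle\nabla f,\nabla d_0\rangle\ge1-\xi/d_0$. Consequently
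\begin{equation}\label{xi}
R\le2\xi/d_0,\qquad|\nabla\xi|^2\le2\xi/d_0 .
\end{equation}
By Laplacian comparison, $L\xi\le3/d_0$, so $L(\xi-4\log f)\le0$ far out. Cutting off near $\Sigma_{r_0}$ and using (\ref{tails}), we get $\int\xi\,d\nu_T\le C\log T$.

By (\ref{bamler}), (\ref{tails}) and Markov's inequality, some point $x$ satisfies $|f(x)-T|\le C\sqrt T$, $R(x)\le C/T$, $\xi(x)\le C\log T$ and $\int d^2(x,\cdot)\,d\nu_T\le CT$. Move $x$ along its trajectory to $o_T\in\Sigma_T$. These bounds persist by (\ref{derivatives}) and (\ref{xi}). On $B(o_T,T/4)$ we have $|\nabla\sqrt\xi|\le CT^{-1/2}$, and (\ref{R-growth}) follows from (\ref{xi}). Outside this ball (\ref{R-growth}) is trivial. The last assertion follows by Gaussian concentration.
\end{proof}

Let $\mathcal C$ be the shrinking cylinder $S^2\times\R^2$ with $R=1/\tau$, where $\tau=-t$. We equip it with the product of the uniform probability measure on $S^2$ and the Gaussian $(4\pi\tau)^{-1}e^{-|y|^2/4\tau}dy$. Let $\iota(\vartheta,y_1,y_2)=(-\vartheta,-y_1,y_2)$.

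\begin{lem}\label{tangent}
As $T\to\infty$, the flows $T^{-1}g(Tt)$, $t<0$, based at $(\phi_T(o_T),-1)$ and equipped with the measures $\nu_{T\tau}$, subconverge smoothly and without loss of mass. The limit is $\mathcal C$ if $\Sigma_r\cong S^3$, and $\mathcal C/\iota$ if $\Sigma_r\cong\RP^3$.
\end{lem}

\begin{proof}
If $T$ is large and $R(x)\le A/T$, then $R\le C(A)/T$ within distance $c(A)\sqrt T$ of the backward trajectory of $x$. By \cite[Lemma 8.3(a)]{P},
\begin{equation}\label{worldline}
W_1\big(P_s(x,\cdot),\delta_{\phi_{-s}(x)}\big)\le C(A)\sqrt T,\qquad0\le s\le T .
\end{equation}
Thus, for fixed $\lambda\in(0,1)$, the point $\phi_{-(1-\lambda)T}(o_{\lambda T})$ lies within distance $C(\lambda)\sqrt T$ of $o_T$. Apply Proposition \ref{split} at $o_{\lambda T}$ and let $\lambda\to0$. We get a limit on $(-\infty,0)$ with $\sup R(\cdot,-\lambda)\ge c/\lambda$. Its model cannot be the Bryant soliton. So the model is cylindrical, with singular time $0$.

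By Lemma \ref{center} the measures are tight. Their limits solve the conjugate heat equation and have variance $O(\tau)$. Testing against separated solutions of the heat equation shows that they are uniform on the spheres and Gaussian in the flat directions, about some center.

If $\Sigma_r\cong S^3$, the twisted model does not occur and we are done. Let $\Sigma_r\cong\RP^3$. Choose $y_r\in\Sigma_r$ on the central $\RP^2$ of the unique twisted cap. For $s$ comparable to $R(y_r)^{-1}$, the point $\phi_{-s}(y_r)$ is again at the center of the twisted cap of its level set, and $R^{-1}$ has increased by $(1+o(1))s$. Hence $rR(y_r)\to1$ and $d(\phi_{-r}(y_r),y_{2r})\le C\sqrt r$. By (\ref{worldline}),
\[
W_1(\delta_{y_{2r}},\nu_{2r})\le W_1(\delta_{y_r},\nu_r)+C\sqrt r .
\]
Summing, $W_1(\delta_{y_r},\nu_r)\le C\sqrt r$. Taking $r=\tau T$ and then $\tau\to0$ shows that the limit is twisted and that the Gaussian is centered on $\{y_1=0\}$.
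\end{proof}

\subsection{The pinching cannot decay at a polynomial rate}
Let $\epsilon=1/320$. Where $\hat a$ is small, Lemma \ref{ahat} gives
\[
\frac{L(\hat a^{1/2}R^\epsilon)}{\hat a^{1/2}R^\epsilon}\le|\nabla\log R|\,|\nabla\log\hat a|-\tfrac14|\nabla\log\hat a|^2-\tfrac\epsilon2R\le|\nabla\log R|^2-\tfrac\epsilon2R .
\]
The right side is negative far out on $\{\hat a\le2c_2\}$, if $c_2>0$ is small. Also $LR^\epsilon\le0$. So, for large $C$, the function
\[
u=\min\big\{\min(\hat a,c_2)^{1/2}R^\epsilon+Ce^{-f/2},\ 1\big\},
\]
extended by $1$ over the compact part, satisfies $Lu\le0$ on $M$.

\begin{lem}\label{slow}
There are arbitrarily large $r$ with $\min_{\Sigma_r}u\ge r^{-1/40}$.
\end{lem}

\begin{proof}
Suppose not. For every large $T$ there is then $x\in\Sigma_{\sqrt T}$ with $u(x)\le T^{-1/80}$. By (\ref{wang}), $(\int u\,d\nu_T)^2\le CP_Tu(x)\le CT^{-1/80}$. Fix a large $r_1$; integrals below are taken over $\{f\ge r_1\}$. Since $R\ge c/f$, (\ref{tails}) gives
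\begin{equation}\label{poly}
\int\hat a^{1/2}d\nu_T\le CT^{-1/320}.
\end{equation}
From this we shall construct a vector field which is too close to being parallel.

\emph{Step 1. An initial vector field.}
As $\Rm>0$, both $G$ and $\Ric$ are nonnegative, with $LG\le0$ and $L\Ric\le0$. We apply Lemma \ref{smp} at a point $x$ with $\varrho=cR(x)^{-1/2}$; its hypotheses follow from (\ref{derivatives}). Taking $S=G/R(x)$ and using (\ref{LG}), we get $k_2\le CR\hat a^{1/8}$. Hence $\lambda_2\le CR\hat a^{1/8}$. Taking $S=\Ric/R(x)$, we then get $|(\nabla\Ric)v|\le CR^{3/2}\hat a^{1/64}$ for unit vectors $v$ in the span of the two lowest eigenvectors of $\Ric$.

Where $(\lambda_1+\lambda_2)/R$ is small, this span is a smooth plane field which almost contains $\nn$, and $\lambda_3-\lambda_2\ge R/4$. Let $e$ be a unit vector in this plane orthogonal to $\nn$. It points along the tube, and $|\nabla e|\le CR^{1/2}\hat a^{1/64}$.

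If $\Sigma_r\cong S^3$, we orient $e$ towards one of the two caps, chosen continuously in $r$. If $\Sigma_r\cong\RP^3$, we do this on the double cover of the end. Then $e$ is odd under the deck transformation. We call this the twisted case. All vector fields below are then odd, so their norms and other quadratic expressions are defined on $M$.

Let $\chi_1=\chi_1(f)$ be a cutoff which vanishes for $f\le r_1$ and equals $1$ for $f\ge r_1+1$. Multiplying $e$ by $\chi_1$ and by a cutoff in $(\lambda_1+\lambda_2)/R$, we obtain a smooth field $X_*\perp\nabla f$ with
\begin{equation}\label{initial}
|X_*|\le1,\qquad|\nabla X_*|\le CR^{1/2}\hat a^{1/64},\qquad\lim_{T\to\infty}\int\chi_1|X_*|^2d\nu_T=1 .
\end{equation}
The limit follows from Lemma \ref{tangent}.

\emph{Step 2. The heat flow.}
Given $T_*$, solve $(\partial_\tau+L)X=0$ for $\tau\le T_*$ on $\{f\ge r_1-1\}$, with $X(T_*)=X_*$ and zero boundary values. Then $|X|\le1$, and $|\nabla X|\le C$ on $\{f\ge r_1\}$, uniformly in $T_*$. For $b\in\R$ let
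\[
h_b=\nabla(X-b\nabla f)=\nabla X-b\Ric .
\]
In the twisted case we only allow $b=0$. Since $L\nabla f=0$, commuting derivatives gives the Lichnerowicz equation $(\partial_\tau+L)h_{ij}=-2R_{ikjl}h_{kl}$ for $h=h_b$.

On symmetric tensors, $R_{ikjl}h_{ij}h_{kl}\le\lambda_4|h|^2$, because the sectional curvature is positive. On skew tensors it is at most $\lambda_{\max}(\Rm)|h|^2\le(\lambda_4+CR^{3/2})|h|^2$. Fix $p\ge16$ with $(p-1)\theta\ge4$. By Lemma \ref{barrier} and the convexity of $(s,t)\mapsto s^pt^{1-p}$,
\[
V(h)=|h|^p\psi^{1-p}\quad\text{satisfies}\quad(\partial_\tau+L)V(h)\ge0\quad\text{on }\{f\ge r_1\}.
\]
Define $\gamma\in(0,\frac14)$ by $1+\gamma=\frac{5(p-1)}{4p}$, and introduce the norms
\[
[h]_T=T^{-\gamma}\|V(h(T))\|_{L^2(\nu_T)}^{1/p}\asymp T^{-\gamma}\|R^{-1-\gamma}h(T)\|_{L^{2p}(\nu_T)} .
\]
By (\ref{derivatives}), (\ref{bamler}) and (\ref{tails}), $[\Ric]_T\asymp1$ and $[\nabla X]_T\le CT$. Together with (\ref{poly}) and (\ref{initial}), this gives
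\begin{equation}\label{apriori}
|b|\le C(T+[h_b]_T),\qquad[\nabla X]_{T_*}\le CT_*^{\frac12-\delta},\qquad\delta=\frac1{640p}.
\end{equation}

The function $(V(h_b)-C(1+|b|)^pe^{-f/4})_+$ vanishes near $\Sigma_{r_1}$. So it extends by zero to a subsolution on $M$ of polynomial growth. Put $\beta=1/(32p)$. For $1\le T\le T'\le T_*$, (\ref{tails}) gives
\begin{equation}\label{monotone}
T^\gamma[h_b]_T\le T'^\gamma[h_b]_{T'}+C(1+|b|)e^{-2\beta T}.
\end{equation}
If $T'\ge3T$, then by (\ref{hyper}) the right side also bounds $\|V(h_b(T))\|_{L^4(\nu_T)}^{1/p}$.

\emph{Step 3. Improvement over one scale.}
Let $\alpha=(1-\delta)/2$. We claim that there are $\Lambda$ and $C$ with the following property. If $T$ is large, $\Lambda T\le T_*$ and $m=[h_b]_{\Lambda T}+e^{-\beta T}$, then some $b'$ satisfies
\begin{equation}\label{improve}
|b'-b|\le Cm,\qquad[h_{b'}]_T\le\Lambda^{-\alpha}m .
\end{equation}

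Fix a large $\Lambda$, and suppose that this fails along a sequence $T\to\infty$, with $b$ and $T_*$ depending on $T$. By (\ref{apriori}), the error term in (\ref{monotone}) is $o(m)$. By Lemma \ref{tangent} and interior estimates, the endomorphism fields $Th_b/m$ subconverge to a solution $h$ of the Lichnerowicz equation on $\mathcal C$, for $1\le\tau<\Lambda$. It satisfies $\tau\|h(\tau)\|_{L^{2p}}\le C(\Lambda/\tau)^\gamma$. In the twisted case $h$ is odd under $\iota$.

Write $h=w_1g_S+w_2\omega_S+h'$, where $g_S$ and $\omega_S$ are the metric and the area form of the sphere factor, and $h'$ is orthogonal to both. Then $\tau w_1$ and $\tau w_2$ solve the heat equation, and $|h'|$ is a subsolution. The skew part of $h_b$ is an exact form, so $w_2$ has mean zero. Since $\Ric=g_S/2\tau$, we can subtract $b_\infty\Ric$, with $|b_\infty|\le C$, so that $w_1$ has mean zero as well. In the twisted case $b_\infty=0$.

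The Poincar\'e constant of $\mathcal C$ at time $-\tau$ is $2\tau$. So $\tau^{-1/2}\|w\|_{L^2}$ is nondecreasing in $\tau$ for every solution $w$ of the heat equation with mean zero. Comparing $\tau=2p$ with $\tau=\Lambda/2$ gives $\|h-b_\infty\Ric\|_{L^2}\le C\Lambda^{-1/2}$ at $\tau=2p$. The function $\tau|h-b_\infty\Ric|$ is a subsolution. Hypercontractivity on $\mathcal C$ therefore yields
\[
\|h-b_\infty\Ric\|_{L^{2p}}\le C\Lambda^{-1/2}\quad\text{at }\tau=1,
\]
with $C$ independent of $\Lambda$.

Put $b'=b+mb_\infty$. The $L^4$ bound after (\ref{monotone}), and (\ref{tails}) for the term $\Ric$, make the integrands defining $[h_{b'}]_T/m$ uniformly integrable. Hence $\limsup[h_{b'}]_T/m\le C\Lambda^{-1/2}$. For large $\Lambda$ this is a contradiction, and the claim follows.

\emph{Step 4. Iteration.}
Let $T_0$ be large, $T_j=\Lambda^jT_0$ and $T_*=T_J$. Starting from $b_J=0$, define $b_{J-1},\dots,b_0$ by (\ref{improve}). The numbers $m_j=[h_{b_j}]_{T_j}$ satisfy
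\[
T_j^{-\alpha}m_j\le T_{j+1}^{-\alpha}m_{j+1}+e^{-\beta T_j},\qquad T_J^{-\alpha}m_J\le CT_J^{-\delta/2}.
\]
Choose $J$ very large, depending on $T_0$. Then $m_j+|b_j-b_0|\le Ce^{-\beta T_0}T_j^\alpha$ for all $j$. Also $|b_0|\le CT_0$ by (\ref{apriori}).

Let $Y=X-b_0\nabla f$. Then $|Y|\le CT_0$, and (\ref{monotone}) gives $[\nabla Y]_\tau\le Ce^{-\beta T_0}\tau^\alpha$ for $T_0\le\tau\le T_*$. By H\"older's inequality and Lemma \ref{center},
\begin{equation}\label{almost-parallel}
\int|\nabla Y|^2d\nu_\tau\le Ce^{-2\beta T_0}\tau^{-1-\delta}\log^4\tau .
\end{equation}
Since $(\partial_\tau+L)|Y|^2=2|\nabla Y|^2$, we have
\[
\frac d{d\tau}\int\chi_1|Y|^2d\nu_\tau\le2\int|\nabla Y|^2d\nu_\tau+CT_0^2e^{-\tau/4}.
\]
At $\tau=T_*$ we have $|Y|\ge|X_*|$, because $X_*\perp\nabla f$. So (\ref{initial}) and (\ref{almost-parallel}) give $\int\chi_1|Y|^2d\nu_{T_0}\ge\frac12$. By Proposition \ref{positive} and (\ref{tails}),
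\[
\int\chi_1\Ric(Y,Y)\,d\nu_{T_0}\ge e^{-o(T_0)} .
\]
On the other hand,
\[
\Ric(Y,Y)=\Div(\nabla_YY-Y\Div Y)+(\Div Y)^2-\tr(\nabla Y\circ\nabla Y).
\]
Integrating by parts and using (\ref{bamler}) and (\ref{almost-parallel}), we see that the same integral is at most $CT_0e^{-\beta T_0}$. This is impossible for large $T_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good-level}]
Take $r$ from Lemma \ref{slow}. Then $\hat a\ge\frac14r^{-1/20}$ on $\Sigma_r$. On the intrinsic ball of radius $r^{3/4}$ about $o_r$ in $\Sigma_r$, (\ref{R-growth}) gives $R\le Cr^{-1/2}$. By the Gauss equation, the sectional curvature of this ball is at least
\[
k_1\ge R(\hat a-CR^{1/2})\ge cr^{-21/20}.
\]
By Myers' argument, minimizing geodesics of $\Sigma_r$ starting at $o_r$ have length at most $Cr^{21/40}$. So the ball is all of $\Sigma_r$, and (\ref{R-growth}) improves to $R\le Cr^{-19/20}$ on $\Sigma_r$. This bound extends to $\{f\ge r\}$, since $R$ decreases along $\nabla f$.
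\end{proof}

\section{Construction of the positively curved soliton}

Fix a large level $s$ as in Proposition \ref{good-level}. Let $\widetilde M$ be the universal cover of $\{f\ge s\}$. Its deck group $\Gamma=\pi_1(\Sigma_s)$ is finite. We keep the notation $g$, $f$, $\phi_t$ on $\widetilde M$.

\begin{lem}\label{filling}
There is a complete manifold $(\widehat M,\hat g)$ with $\Rm>0$ and an isometric $\Gamma$-action, which outside a compact set is equivariantly isometric to $\{f>s+1\}\subset\widetilde M$.
\end{lem}

\begin{proof}
Let $\sigma$ be the induced metric on $\partial\widetilde M$, and put $\epsilon=s^{-3/4}$. By Proposition \ref{good-level}, the sectional curvature of $\sigma$ is greater than $\epsilon^2$, and the second fundamental form with respect to $\nn$ satisfies $0<\mathrm{II}<\frac\epsilon2\sigma$.

Deruelle \cite{Der} proved that a cone over a closed simply connected manifold with $\Rm\ge I$ is the asymptotic cone of a unique expanding gradient soliton with $\Rm\ge0$. We apply this to $d\varrho^2+\epsilon^2\varrho^2\sigma$, and get an expander $(g_e,F_e)$ with $\nabla^2F_e=\Ric+\frac12g_e>0$. The action of $\Gamma$ extends to the expander by uniqueness, as in \cite{Lai}. Indeed, the expander is obtained by continuation from a rotationally symmetric one along the Ricci flow of the link, and this path is $\Gamma$-invariant.

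We insert the expander at the vertex, following an idea of \cite{GS}, but we first bend it. The metric $\lambda^2g_e+4\epsilon^2d(\lambda^2F_e)^2$ is the metric of the graph of a strictly convex function. It has $\Rm>0$ by the Gauss equation. As $\lambda\to0$, it converges smoothly away from the vertex to
\[
g_c=(1+\epsilon^2\varrho^2)\,d\varrho^2+\epsilon^2\varrho^2\sigma,
\]
which has $\Rm>0$ for the same reason. For small $\lambda$ we interpolate equivariantly between the two metrics near $\varrho=1/(2\epsilon)$, and cut at $\varrho=1/\epsilon$. We obtain a compact manifold with $\Rm>0$, boundary metric $\sigma$, and second fundamental form $\frac\epsilon{\sqrt2}\sigma>\mathrm{II}$. Attach it to $\widetilde M$.

It remains to smooth the corner. Near it the metric is $dt^2+\sigma_t$, and the one-sided derivatives at $t=0$ satisfy $\sigma'_->\sigma'_+>0$. Mollify in $t$ with a kernel which is positive exactly on $(-\eta,\eta)$, and return to the original metric by a fixed cutoff. On $[-\eta,\eta]$, up to errors tending to zero with $\eta$,
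\[
\sigma'=(1-\vartheta)\sigma_-'+\vartheta\sigma_+',\qquad\sigma''=(1-\vartheta)\sigma_-''+\vartheta\sigma_+''-\vartheta'(\sigma_-'-\sigma_+'),
\]
where $\vartheta$ increases from $0$ to $1$. The last term adds a nonnegative operator to the radial block of $\Rm$. So $\Rm>0$ where $\vartheta$ is close to $0$ or $1$. Elsewhere $\vartheta'\ge c/\eta$, so the radial block is very large and the mixed block is bounded. The tangential block $\Rm_\sigma-\frac14\sigma'\wedge\sigma'$ is uniformly positive, since $0<\sigma'\le\sigma'_-$. Hence $\Rm>0$ for small $\eta$.
\end{proof}

Let $\hat g(t)$, $0\le t<T_{\max}$, be the maximal complete Ricci flow from $\hat g$ with curvature bounded on compact time intervals. It is $\Gamma$-invariant and has $\Rm>0$. We compare it with $g(t)$ on the sets $\{f_t\ge r\}=\phi_{-t}(\{f\ge r\})$, where $f_t=f\circ\phi_t$. Note that $-1\le\partial_tf_t\le-\frac12$.

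\begin{lem}\label{stability}
If $s$ is large, there are $c>0$ and constants $C_j$, independent of $t<T_{\max}$, such that
\[
|\nabla^j(\hat g(t)-g(t))|_{g(t)}\le C_je^{-cf_t}\quad\text{on }\{f_t\ge4s\}.
\]
\end{lem}

\begin{proof}
Until the last paragraph, constants do not depend on $s$. Put $\varrho=s^{1/10}$. By Proposition \ref{good-level} and noncollapsing, the $g$-balls of radius $2\varrho^{3/2}$ centered in $\{f\ge2s\}$ become Euclidean after rescaling, as $s\to\infty$. Let $h=\hat g(t)-g(t)$. Let $A$ be the difference of the two connections, and $S$ the difference of the two $(3,1)$ curvature tensors. Fix a small $\epsilon_1>0$, and let $t_1\le T_{\max}$ be maximal such that
\begin{equation}\label{bootstrap}
|h|+\varrho|A|\le\epsilon_1\quad\text{on }\{f_t\ge3s+\varrho^2\},\ t<t_1 .
\end{equation}

Suppose that $t<t_1$ and $f_t(x)\ge3s-\varrho^2$. Let $t'=\max(t-10\varrho^2,0)$. Then either $t'=0$ or $f_{t'}(x)\ge3s+4\varrho^2$. In both cases the $\hat g(t')$-ball of radius $\varrho^{3/2}$ about $x$ is almost Euclidean. Pseudolocality (\cite[Theorems 10.1 and 10.3]{P}, \cite{CTY}) gives $|\widehat{\Rm}|(x,t)\le C\varrho^{-2}$. By Shi's estimates and integration over $[t',t]$, the two metrics are uniformly equivalent on $\{f_t\ge3s\}$, and there
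\[
|h|+\varrho|A|\le C,\qquad|\hat\nabla^j\widehat{\Rm}|\le C_j\varrho^{-2-j}.
\]

Kotschwar's computation \cite{Ko} now gives
\begin{gather*}
|\partial_th|\le C|S|,\qquad|\partial_tA|\le C(\varrho^{-3}|h|+\varrho^{-2}|A|+|\nabla S|),\\
|(\partial_t-\Delta)S-\Div U|\le C(\varrho^{-4}|h|+\varrho^{-3}|A|+\varrho^{-2}|S|),
\end{gather*}
where $|U|\le C(\varrho^{-3}|h|+\varrho^{-2}|A|)$. Put
\[
\mathfrak e=|h|^2+\varrho^2|A|^2+\varrho^4|S|^2,\qquad D=f_t-3s,\qquad w=\chi(D)^2e^{\eta D},
\]
where $\chi$ increases from $0$ to $1$ on $[0,1]$. Integrating by parts and absorbing the terms with $\nabla S$, we get
\[
\frac d{dt}\int\mathfrak e\,w\le\int\mathfrak e\Big(C\varrho^{-2}w+\partial_tw+C\frac{|\nabla w|^2}w\Big)\le\Big(C\varrho^{-2}-\frac\eta2+C\eta^2\Big)\int\mathfrak e\,w+Cs^4 .
\]
The last term bounds the volume of $\{0\le D\le1\}$. The integrals are finite: replace $w$ by $we^{-2\eta(D-k)_+}$, apply Gronwall's inequality, and let $k\to\infty$. Fix $\eta$ small and then $s$ large. Since $\mathfrak e=0$ at $t=0$, we obtain $\int\mathfrak e\,w\le Cs^4$ for all $t<t_1$.

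Thus on unit balls centered in $\{D\ge\varrho^2\}$, the $L^2$ norms of $h$, $A$ and $S$ are at most $Ce^{-\eta D/4}$. The tensors $S_j=\hat\nabla^j\widehat{\Rm}-\nabla^j\Rm$ are uniformly Lipschitz, and $\nabla S_j=S_{j+1}+O(|A|)$. By induction, $|S_j|\le C_je^{-c_jD}$ there. We have $\partial_th=O(|S_0|)$ and $\partial_tA=O(|S_1|+|h|)$, and at a fixed point $D$ decreases at rate at least $\frac12$. Integrating from time $0$, we get $|h|+|A|\le Ce^{-cD}$ on $\{D\ge\varrho^2\}$. For large $s$ this improves (\ref{bootstrap}). Hence $t_1=T_{\max}$.

The same integration shows inductively that each $\nabla^jA$ decays exponentially in $D$. Interpolation gives a common exponent.
\end{proof}

\begin{prop}\label{limit-soliton}
We have $T_{\max}=\infty$. For some $t_i\to\infty$, the manifolds $(\widehat M,\hat g(t_i))$ converge to a complete steady gradient Ricci soliton $(N,\bar g,F)$ with $\Rm>0$ and an isometric $\Gamma$-action. Moreover, for some $r_2$ there is an equivariant embedding $\Psi$ of $\{f\ge r_2\}\subset\widetilde M$ into $N$, whose image has bounded complement, such that $|\nabla^j(\Psi^*\bar g-g)|\le C_je^{-cf}$.
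\end{prop}

\begin{proof}
The mean curvature of $\Sigma_r$ is at least $c/r$. By Lemma \ref{stability} we can therefore fix $r_2$ such that the boundary of the compact domain $D_t=\widehat M\setminus\{f_t>r_2\}$ has $\hat g(t)$-mean curvature at least $c'>0$ for all $t$. Since the Ricci curvature is positive, every point of $D_t$ lies within distance $3/c'$ of $\partial D_t$. The geometry outside $D_t$ is controlled by Lemma \ref{stability}. So the diameter of $D_t$ is bounded, and by volume comparison all unit balls of $\hat g(t)$ have volume at least $c>0$.

Perelman's estimate \cite[Corollary 11.6]{P} for flows with $\Rm\ge0$ and such a volume bound gives $R_{\hat g(t)}\le C+C/t$. Hence $T_{\max}=\infty$, and the flow has uniformly bounded geometry.

Let $R^*=\limsup_{t\to\infty}\sup R_{\hat g(t)}$. It is positive by Lemma \ref{stability}. Choose $t_i\to\infty$ and points $z_i$ with $R_{\hat g(t_i)}(z_i)\to R^*$. By the same lemma, $z_i$ stays at bounded distance from $D_{t_i}$. The flows $(\widehat M,\hat g(t_i+t),z_i)$ subconverge to a complete eternal flow on a manifold $N$, with bounded nonnegative curvature operator. Its scalar curvature attains its space-time maximum $R^*$.

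The $\Gamma$-actions and the embeddings $\phi_{-t_i}:\{f\ge r_2\}\to\widehat M$ subconverge as well. This gives $\Psi$ and the stated estimate. By Lemma \ref{stability} and Proposition \ref{positive}, each time slice of the limit has $\Rm>0$ far out. So $\Rm>0$ everywhere by the strong maximum principle, and $N$ is diffeomorphic to $\R^4$. By Hamilton's theorem on eternal solutions \cite{Ham}, the limit is a steady gradient soliton.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{main-positive}]
For orientable $M$ this is Proposition \ref{positive}. Suppose that $M$ is not orientable. Its orientation cover satisfies the same hypotheses, so $\Rm>0$ far out in $M$. The large level sets of $M$ then have positive sectional curvature, and they are orientable by Synge's theorem. Hence the orientation cover has two ends, which contradicts \cite{MW}. So $M$ is always orientable.
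\end{proof}

\begin{proof}[Proof of Theorem \ref{main-end}]
Take $(N,\bar g,F)$, $\Gamma$ and $\Psi$ from Proposition \ref{limit-soliton}, and let $Z=\nabla(F\circ\Psi-f)$. By the two soliton equations, $\nabla Z$ and its derivatives decay exponentially. So does $\Ric(Z)=\Div\nabla Z-\nabla\Div Z$. Theorem \ref{main-positive} now shows that $Z$ itself decays exponentially. Integrating along trajectories and level sets, we see that $F\circ\Psi-f$ tends exponentially to a constant. We subtract this constant from $F$, which gives (\ref{exp}). In particular $R_{\bar g}+|\nabla F|^2=1$, and $F$ is proper and $\Gamma$-invariant.

The strictly convex function $F$ has a unique minimum point, which $\Gamma$ fixes. An element of $\Gamma$ which fixes another point also fixes the trajectory of $\nabla F$ through that point. Since $\Gamma$ acts freely on the end, this element is the identity.

Next, $N$ is noncollapsed on all scales. Indeed, $R_{\bar g}\ge c/F$ far out. So a ball $B(x,r)$ on which $|\Rm|\le r^{-2}$ has $r\le C(1+|F(x)|)^{1/2}$. If $F(x)$ is large, the ball lies in the end, and we use (\ref{exp}) and the noncollapsing of $M$. Otherwise $x$ and $r$ range over bounded sets.

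In case (A) of Proposition \ref{dichotomy}, $N$ is asymptotically cylindrical. It is then the Bryant soliton by \cite{Br1}. In case (B), $|\Gamma|\le2$, and $N$ has noncompact models, so it is not the Bryant soliton. By \cite[Theorem 1.4]{Deng}, any other complete noncollapsed $4d$ steady gradient soliton with $\Rm>0$ belongs to Lai's family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-decay}]
In case (A), $Rf\to\frac32$ by Proposition \ref{dichotomy}. In case (B), \cite[Corollary 1.2]{Deng} states that the maximum of the scalar curvature on the distance sphere of radius $r$ about the tip of $N$ is $(1+o(1))\log r/r$. On $N$, the ratio of $F$ to the distance tends to $1$, and $R$ decreases along $\nabla F$. So the same holds on $\{F=r\}$, and by (\ref{exp}) it holds on $\Sigma_r$.

Finally, suppose that $M$ is simply connected at infinity. Then $\Gamma$ is trivial. In case (A), $M$ is asymptotic to $S^3\times\R$, and so it is the Bryant soliton by \cite[Theorem 1.1]{CL}.
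\end{proof}

\end{document}
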